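\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\cP{\mathcal{P}}
\newcommand\cN{\mathcal{N}}
\newcommand\osc{\operatornamewithlimits{osc}}

\begin{document}

\title[Harnack's inequality with drift in $L_{d+1}$]
{On Harnack's inequality for diffusion processes with drift in $L_{d+1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Krylov constructed strong Markov processes with measurable uniformly
nondegenerate diffusion and drift in $L_{p,q}$, $d/p+1/q=1$, for instance
in $L_{d+1}(\bR^{d+1})$. He proved Harnack's inequality for them under an
additional condition of Morrey type and conjectured that this condition
can be dropped. We prove the conjecture, with a constant depending on the
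drift only through its norm. For finite $p,q$, such an inequality holds
for all ellipticity constants if and only if $d/p+1/q\le1$. We also show
that caloric functions are H\"older continuous off a small exceptional
set.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $\delta\in(0,1)$, and let $p,q\in[1,\infty)$ satisfy
\begin{equation}\label{pq}
\frac dp+\frac1q=1 .
\end{equation}
We write $\bS_\delta$ for the set of symmetric $d\times d$ matrices with
spectrum in $[\delta,\delta^{-1}]$ and consider the equation
\begin{equation}\label{sde}
x_s=x+\int_0^s\sigma(t+r,x_r)\,dw_r+\int_0^sb(t+r,x_r)\,dr,
\end{equation}
where $\sigma$ is Borel and $\bS_\delta$-valued and $b$ belongs to the
mixed-norm space $L_{p,q}$ defined below. The model case is $p=q=d+1$,
that is, $b\in L_{d+1}(\bR^{d+1})$.

Krylov \cite{K1} constructed strong Markov processes whose trajectories
solve \eqref{sde}. In \cite[Theorem 4.4]{K2} he proved Harnack's
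inequality for their caloric functions under the further assumption that,
on all parabolic cylinders,
\begin{equation}\label{morrey}
\|b\|^q_{L_{p,q}(C_r(t,x))}\le\bar b_r\,r,
\end{equation}
where $\bar b_r$ is bounded, and is small for small $r$. This is a genuine
restriction, because the space $L_{p,q}$ is supercritical: magnifying a
cylinder of radius $r$ to unit size multiplies $\|b\|^q$ by $1/r$. In
Remark 4.1 of \cite{K2} it is conjectured that Harnack's inequality
survives without \eqref{morrey}, and the question of H\"older continuity
is raised.

We prove this conjecture for all $p,q$ in \eqref{pq}. Namely, if $u\ge0$
is caloric in $\bar C_{2R^2,R}$ and
$K=R^{-1/q}\|b\|_{L_{p,q}(C_{2R^2,R})}$, then
$$
u(R^2,0)\le\cN(d,\delta,p,K)\,u(0,x),\qquad|x|\le R/2.
$$
No smallness of $K$ is required.

Section \ref{s2} treats general It\^o processes whose drift has arbitrarily
large norm. There we bound from below the time spent in sets of positive
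measure and bound from above the probability of a fast exit from a ball.
Both estimates come from one barrier with bounded gradient.

Section \ref{s3} contains the main result, Theorem \ref{main}. The
constant $\cN$ is exponential in a power of $K$ if $p\le d+1$, and doubly
exponential if $p>d+1$. The two cases need different arguments.

In Section \ref{s4} we pass to solutions of parabolic equations. We also
prove H\"older continuity outside an exceptional set, which for
$b\in L_{d+1}$ has zero one-dimensional parabolic Hausdorff measure.

The examples of Section \ref{s5} show that, whenever $d/p+1/q>1$,
Harnack's inequality fails for some $\delta$, even for drifts of
arbitrarily small norm. They also show that the double exponential is
unavoidable for $p>d+1$. Known results that we rely on are stated in
Section \ref{app}.

For bounded $b$ Harnack's inequality is due to Krylov and Safonov
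\cite{KS}, and for elliptic equations with $b\in L_d$ to Safonov
\cite{Sa}. Chen \cite{Ch} treats parabolic equations under
\eqref{morrey} with $p=q=d+1$ and bounded, not necessarily small,
$\bar b_r$. The most general results known to us are in Krylov's recent
book \cite{K3}. All of these control the drift on every small scale in a
dilation invariant way, and all of them also yield H\"older continuity.
Under our assumption continuity can fail; an example with $b\in L_{d+1}$ is given in the
appendix of \cite{Ch}.

For the heat equation with a supercritical \emph{divergence free} drift, a
Harnack inequality on a single scale was obtained by Albritton and Dong
\cite{AD}. Their proof uses energy estimates, which are not available
here, but the selection of good surfaces and the use of rapidly moving
drifts in counterexamples both appear in \cite{AD}. Sorting points by the
size of the gradient, as we do in Lemma \ref{barrier}, goes back to
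Aleksandrov's elliptic estimate (see \cite[\S9.1]{GT}). The iterations in
Section \ref{s3} follow the scheme of Landis and of \cite{KS}, and the
covering argument in Section \ref{s4} is that of \cite{CKN}.

Our notation follows \cite{K2}. The open ball of radius $R$ centered at
$x$ is $B_R(x)$, and
$$
C_{T,R}(t,x)=[t,t+T)\times B_R(x),\qquad C_R(t,x)=C_{R^2,R}(t,x).
$$
The center is omitted when it is the origin. The parabolic boundary
$\partial'C$ of a cylinder consists of its top and its lateral surface.
Lebesgue measure is $|\cdot|$, and $I_G$ is the indicator of $G$. We set
$$
\|f\|=\|f\|_{L_{p,q}}=
\begin{cases}
\big(\int(\int|f|^p\,dx)^{q/p}\,dt\big)^{1/q}&\text{if }p\ge q,\\[2pt]
\big(\int(\int|f|^q\,dt)^{p/q}\,dx\big)^{1/p}&\text{if }p\le q,
\end{cases}
$$
and $\|f\|_{L_{p,q}(G)}=\|fI_G\|$. Under \eqref{pq}, $p\ge q$ means
$p\ge d+1$. Put $\bar p=\max(p,q)$ and $\nu=\bar p/q$. The reverse
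Minkowski inequality for exponents at most one shows that, for disjoint
Borel sets $G_j$,
\begin{equation}\label{super}
\sum_j\|fI_{G_j}\|^{\bar p}\le\|f\|^{\bar p}.
\end{equation}
Unless stated otherwise, the constants $N$ depend only on $d,\delta,p$,
and on $\kappa$ where this parameter is present. They never depend on $K$
unless this is indicated.

\section{Processes of diffusion type with large drift}\label{s2}

By an \emph{It\^o process} we mean
$$
x_t=x_0+\int_0^t\sigma_s\,dw_s+\int_0^tb_s\,ds,
$$
where $x_0$ is nonrandom, $\sigma_t$ and $b_t$ are progressively
measurable, $\sigma_t\in\bS_\delta$, and $b_t$ is locally integrable in $t$.
Let $Q=C_{2,1}$, and let $\tau$ be the first exit time of $(t,x_t)$
from $Q$.

\begin{theorem}\label{key}
Let $\kappa\in(0,1)$ and $|x_0|\le1-\kappa$. Suppose that
$|b_t|\le h(t,x_t)$ for $t<\tau$, where $\|h\|_{L_{p,q}(Q)}\le K$. Then
the following holds with $c=\exp(-N(1+K^{\bar p}))$.

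(i) If $\Gamma\subset C_1(1,0)$ is Borel and $|\Gamma|\ge\kappa|C_1|$, then
$$
E\int_0^\tau I_\Gamma(t,x_t)\,dt\ge c.
$$

(ii) For $T\in(0,1]$ we have $P(\tau\le T)\le e^{-c/T}$, and in particular
$P(\tau>T)\ge c/2$. For this it is enough that
$\|h\|_{L_{p,q}(C_{T,1})}\le K$.
\end{theorem}

The proof needs some preparation. Introduce the concave Pucci operator
$$
\cP(u'')=\min_{\sigma\in\bS_\delta}\tfrac12\operatorname{tr}(\sigma^2u'').
$$
Fix $\Gamma$ as in (i) and put $f=I_\Gamma$. By Theorem \ref{dkl} there is
$\psi\in W^{1,2}_{d+3}(Q)$ such that
$$
\partial_t\psi+\cP(D^2\psi)=-f\quad\text{in }Q,\qquad
\psi=0\quad\text{on }\partial'Q.
$$
A Borel choice of the minimizer in $\cP$ turns this into a linear equation
without drift. Hence Theorems \ref{ito}, \ref{ks}, and \ref{dkl} give
\begin{equation}\label{psi}
0\le\psi\le2,\qquad|D\psi|\le N_0,\qquad\psi(0,x_0)\ge c_0,
\end{equation}
where $N_0=N_0(d,\delta)$ and $c_0=c_0(d,\delta,\kappa)\in(0,1)$.

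Next take a continuous $g\ge0$ on $\bar Q$ with
$\|g\|_{L_{p,q}(Q)}\le K+1$ and a number $n\ge1$. Let
$\phi\in W^{1,2}_{d+3}(Q)$ vanish on $\partial'Q$ and solve
\begin{equation}\label{phi}
\partial_t\phi+\cP(D^2\phi)=H-f,\qquad H:=g|D\phi|+n(|D\phi|-1)_+ .
\end{equation}
The last term of $H$ penalizes large gradients. The point of the next
lemma is that the lower bound does not depend on $n$.

\begin{lemma}\label{barrier}
In $Q$ we have $0\le\phi\le\psi$ and $\phi\ge\lambda_0(\psi-c_0/2)$, where
$\lambda_0=\exp(-N(1+K^{\bar p}))$.
\end{lemma}

\begin{proof}
Since $0\le H\le(g+n)|D\phi|$, the inequalities $0\le\phi\le\psi$ follow
from the maximum principle for linear equations with bounded coefficients.
Note also that $H$ is bounded.

Let $N_1=N_0+1$. For an integer $k\ge0$ put
$$
\lambda=2^{-k}/N_1,\qquad v=\lambda\psi-\phi,\qquad
\beta_k=2^k\big\|g|D\phi|I_{|D\phi|\le2^{-k}}\big\|_{L_{p,q}(Q)}.
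$$
On the set $G=Q\cap\{|Dv|\le\lambda\}$ we have $|D\phi|\le2^{-k}\le1$, so
the penalty vanishes there and
$$
\|HI_G\|\le N_1\lambda\beta_k .
$$
Choose a Borel $\bS_\delta$-valued $\sigma$ such that $a=\sigma^2/2$
satisfies $a^{ij}D_{ij}\phi=\cP(D^2\phi)$. Then
$$
\partial_tv+a^{ij}D_{ij}v\ge(1-\lambda)f-H\ge-H .
$$
Consider the bounded auxiliary drift
$\tilde b=2HI_{Q\setminus G}Dv/|Dv|^2$. Take a weak solution of
\eqref{sde} with coefficients $\sigma,\tilde b$ starting from a point
$z\in Q$. In this proof all integrals are taken along this solution up to
its exit from $Q$. Since $v=0$ on $\partial'Q$, It\^o's formula gives
$$
v(z)+E\int HI_{Q\setminus G}\,dt\le E\int HI_G\,dt .
$$
Let $B=E\int|\tilde b|\,dt$. Since
$|\tilde b|\le2HI_{Q\setminus G}/\lambda$, Theorem \ref{abp} yields
$$
v(z)+\lambda B/2\le N_2(1+B)\|HI_G\|\le N_1N_2\lambda\beta_k(1+B).
$$
If
\begin{equation}\label{small}
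N_1N_2\beta_k\le c_0/2,
\end{equation}
the terms with $B$ can be dropped. We then get $v\le\lambda c_0/2$, that
is, $\phi\ge\lambda(\psi-c_0/2)$ in $Q$.

It remains to find a moderate $k$ satisfying \eqref{small}. Let $\alpha_j$
be the norm of $g$ on $Q\cap\{2^{-j-1}<|D\phi|\le2^{-j}\}$. Then
$\beta_k\le\sum_{j\ge k}2^{k-j}\alpha_j$. By Young's inequality and
\eqref{super},
$$
\sum_k\beta_k^{\bar p}\le2^{\bar p}\sum_j\alpha_j^{\bar p}
\le2^{\bar p}(K+1)^{\bar p}.
$$
Hence \eqref{small} holds for some $k\le N(1+K^{\bar p})$. Since
$\phi\ge0$, we may then replace $\lambda$ by any smaller positive number.
\end{proof}

\begin{proof}[Proof of Theorem \ref{key}]
Fix $\varepsilon\in(0,1)$ and choose a continuous $g\ge0$ with
$\|h-g\|_{L_{p,q}(Q)}\le\varepsilon$. Let $\zeta$ be a smooth probability
density supported in $C_1$. For small $\eta>0$ and $z$ in the closure of
$Q_\eta=C_{2-\eta,1-\eta}$ put
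$$
u^{(\eta)}(z)=\int u(z+\eta z')\zeta(z')\,dz',\qquad
g_\eta(z)=\min_{\bar C_{\eta,\eta}(z)}g,\qquad v=\phi^{(\eta)}.
$$
Let $c_1=\lambda_0c_0/4$. The function $\psi$ is continuous, vanishes on
$\partial'Q$, and does not depend on $n$. Therefore Lemma \ref{barrier}
and \eqref{psi} allow us to fix $\eta$ so small that, for all $n$,
\begin{equation}\label{gap}
v(0,x_0)-\sup_{\partial'Q_\eta}v\ge c_1 .
\end{equation}
We can also arrange that $e:=|f^{(\eta)}-f|+2(h-g_\eta)_+$ satisfies
$\|e\|_{L_{p,q}(Q_\eta)}\le3\varepsilon$.

Jensen's inequality and \eqref{phi} give
$$
\partial_tv+\cP(D^2v)\ge-f^{(\eta)}+g_\eta|Dv|+n(|Dv|-1)_+
\quad\text{in }Q_\eta .
$$
Because $0\le\phi\le2$, the left-hand side is at most $N\eta^{-2}$,
whatever $n$ is. So we can take $n$ so large that $|Dv|\le2$ in $Q_\eta$.
Then
$$
\partial_tv+\cP(D^2v)-h|Dv|\ge-f-e\quad\text{in }Q_\eta .
$$
Apply It\^o's formula to the smooth function $v$ up to the exit time
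$\tau_\eta\le\tau$ from $Q_\eta$. By \eqref{gap},
\begin{equation}\label{path}
\int_0^{\tau_\eta}f(t,x_t)\,dt+\xi\ge c_1+m_{\tau_\eta},\qquad
\xi:=\int_0^{\tau_\eta}e(t,x_t)\,dt .
\end{equation}
Here $m$ is a continuous martingale with $m_0=0$ and
$\langle m\rangle_t\le4\delta^{-2}t$. Moreover,
$E\xi\le N(K)\varepsilon$ by Theorem \ref{abp}. Taking expectations and
letting $\varepsilon\downarrow0$ proves (i).

For (ii) take $\Gamma=C_1(1,0)$. On the event $\{\tau\le T\}$ the first
integral in \eqref{path} vanishes. On this event, therefore, either
$\xi\ge c_1/2$ or $\min_{t\le T}m_t\le-c_1/2$. The exponential martingale
inequality gives
$$
P(\tau\le T)\le2N(K)\varepsilon/c_1+\exp\big(-\delta^2c_1^2/(32T)\big),
$$
and we let $\varepsilon\downarrow0$. The last assertion of (ii) follows by
replacing $b_t$ with $b_tI_{t<T}$.
\end{proof}

\section{Harnack's inequality for diffusion processes}\label{s3}

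Let $b\in L_{p,q,\mathrm{loc}}$. Let $z_s=(t+s,x_s)$, with laws $P_{t,x}$,
be any strong Markov process whose trajectories solve \eqref{sde} (see
Theorem \ref{ito}). As in \cite{K2}, a bounded Borel function $u$ on a set
$G$ is called \emph{caloric} if $u(z)=E_zu(z_{\tau_C})$ for every cylinder
$C=C_{T,R}(t,x)$ with $\bar C\subset G$ and every $z\in C$. Here $\tau_C$
is the exit time from $C$. By the strong Markov property, $\tau_C$ can be
replaced by any smaller stopping time. Continuity of $u$ is not assumed.

\begin{theorem}\label{main}
Let $R>0$ and $K=R^{-1/q}\|b\|_{L_{p,q}(C_{2R^2,R})}$, and let $u\ge0$ be
caloric in $\bar C_{2R^2,R}$. Then
$$
u(t,y)\le\cN u(0,x)\quad\text{for}\quad R^2\le t\le3R^2/2,\quad
|x|,|y|\le R/2,
$$
where, with $N=N(d,\delta,p)$,
$$
\cN=\begin{cases}
\exp\big(N(1+K^{2q})\big)&\text{if }p\le d+1,\\
\exp\exp\big(N(1+K^{p})\big)&\text{if }p>d+1 .
\end{cases}
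$$
\end{theorem}

\begin{remark}
The norm in $L_{p,q}$ is the larger of the two iterated norms. Hence, by
H\"older's inequality in $t$, the theorem implies Harnack's inequality for
all finite $p,q$ with $d/p+1/q\le1$.
\end{remark}

We precede the proof with three lemmas. Put $\omega(G)=\|bI_G\|^q$. By
parabolic dilation, Theorem \ref{key} applies in any cylinder $C$ of
radius $r$, with $K^{\bar p}$ replaced by $(\omega(C)/r)^\nu$.

\begin{lemma}\label{hit}
Let $\kappa\in(0,1)$, $C=C_{2r^2,r}(t,y)$, and let $u\ge0$ be caloric in
$\bar C$. If $u\ge m$ on a Borel set $\Gamma\subset C_r(t+r^2,y)$ with
$|\Gamma|\ge\kappa|C_r|$, then
$$
u(t,x)\ge m\exp\big(-N[1+(\omega(C)/r)^\nu]\big)
\quad\text{for }|x-y|\le(1-\kappa)r .
$$
\end{lemma}

\begin{proof}
For each $s$ we have $u(t,x)\ge mP_{t,x}(s<\tau_C,\,z_s\in\Gamma)$. Average
this over $s\in[r^2,2r^2]$ and use Theorem \ref{key}(i).
\end{proof}

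\begin{lemma}\label{gauss}
Let $\kappa\in(0,1/2]$, $0<T\le2r^2$, $C=C_{T,r}(t,x_*)$, and let $u\ge0$
be caloric in $\bar C$. If $p<q$, assume also that $T\ge\kappa^2r^2$. Then,
for $x,y\in\bar B_{(1-\kappa)r}(x_*)$,
$$
u(t,x)\ge\exp\big(-N[r^2/T+(\omega(C)/r)^\nu]\big)
\inf_{B_{\kappa r}(y)}u(t+T,\cdot).
$$
\end{lemma}

\begin{proof}
We may assume that $r=1$ and $(t,x_*)=0$. Let $m$ be the infimum on the
right. In this proof $c$ stands for positive numbers of the form
$\exp(-N[1+\omega(C)^\nu])$.

\emph{Case 1: $T\ge\kappa^2$.} A linear change of time reduces this case
to $T=2$. It changes $\delta$ by a factor controlled by $\kappa$ and does
not increase the norm of the drift. Let
$\Gamma=[2-\kappa^2/4,2)\times B_{\kappa/2}(y)$. By Theorem \ref{key}(ii),
the process started in $\Gamma$ stays in $B_\kappa(y)$ until time $2$ with
probability at least $c$. Thus $u\ge cm$ on $\Gamma$, and Lemma \ref{hit}
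completes this case.

\emph{Case 2: $T<\kappa^2$.} Then $p\ge q$. Put $v=(y-x)/T$, $P=P_{0,x}$,
and $\hat P=Z\cdot P$, where
$$
Z=\exp\Big(\int_0^T(\sigma^{-1}v)\cdot dw_s
-\frac12\int_0^T|\sigma^{-1}v|^2\,ds\Big).
$$
By Girsanov's theorem, under $\hat P$ the process $\hat x_s=x_s-x-sv$,
$s\le T$, is an It\^o process with drift $b(s,x+sv+\hat x_s)$. For
$p\ge q$ the norm in $L_{p,q}$ is invariant under translations in $x$ that
depend on time. Hence Theorem \ref{key}(ii) shows that the event
$\mathcal A=\{\max_{s\le T}|\hat x_s|<\kappa\}$ has
$\hat P(\mathcal A)\ge c$. It follows that
$$
c^2\le P(\mathcal A)\,EZ^2\le P(\mathcal A)\exp\big(4/(\delta^2T)\big).
$$
On $\mathcal A$ the process stays in $B_1$ and $x_T\in B_\kappa(y)$, so
$u(0,x)\ge mP(\mathcal A)$.
\end{proof}

In the rest of the section we are in the setting of Theorem \ref{main}.
After a dilation we have $R=1$. After adding a small constant to $u$ and
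normalizing, we have $u(0,x_0)=1$ for a given $x_0\in\bar B_{1/2}$. Only
the values of $b$ in $Q=C_{2,1}$ matter, so we now let
$\omega(G)=\|bI_{G\cap Q}\|^q$. For $l\in[1/2,3/4]$ put
$$
\Lambda=1+\omega(Q),\qquad D(l)=[1,1+l]\times\bar B_l,\qquad
M(l)=\sup_{D(l)}u .
$$
We have to prove that $M(1/2)\le\cN$.

\begin{lemma}\label{chain}
Let $(t,y)\in D(3/4)$, $r\le1/16$, and $A,\theta\ge1$, with $\theta=1$ if
$p<q$. Suppose that
\begin{equation}\label{hyp}
\omega\big([t-2\rho^2/\theta,\,t+2r^2]\times B_{4\rho}(y)\big)\le A\rho
\quad\text{for all }\rho\in[r/2,1/32].
\end{equation}
Then $u<m$ on at least half of $C_r(t+r^2,y)$, provided that
$$
\log m\ge N\Lambda^\nu+N(\theta+A^\nu)\log(1/r).
$$
\end{lemma}

\begin{proof}
Suppose that $u\ge m$ on at least half of this cylinder. Put
$r_k=2^{k-1}r$, and let $J$ be the first index with $r_J>1/32$, so that
$J\le\log_2(1/r)$. Define
$$
t_0=t,\qquad t_{k+1}=t_k-r_k^2/\theta,\qquad
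m_k=\inf_{B_{r_k}(y)}u(t_k,\cdot).
$$
By Lemma \ref{hit} and \eqref{hyp} with $\rho=r/2$, we have
$m_0\ge me^{-NA^\nu}$.

For $k<J$ we have $t_{k+1}\ge t-2r_k^2/\theta$. Apply Lemma \ref{gauss}
with $\kappa=1/4$ in the cylinder $[t_{k+1},t_k)\times B_{4r_k}(y)$, using
\eqref{hyp} with $\rho=r_k$. This gives
$m_{k+1}\ge m_ke^{-N(\theta+A^\nu)}$.

Finally, $t_J\in[1/2,2]$, and Lemma \ref{gauss} with $\kappa=1/32$ in
$C_{t_J,1}$ gives $1=u(0,x_0)\ge m_Je^{-N\Lambda^\nu}$. These inequalities
are incompatible if the constant $N$ in the statement is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p\le d+1$]
Now $\nu=1$, and $\omega$ is superadditive by \eqref{super}. The idea is
that \eqref{morrey} holds automatically at all points of most of the
surfaces $\partial'D(l)$.

Put $\xi(t,x)=\max(|x|,t-1)$ and $F(l)=\omega(\{\xi\le l\})$. The function
$F$ is nondecreasing, and $0\le F\le\Lambda$. By the one-dimensional
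maximal inequality there is a set $G\subset[1/2,5/8]$ with $|G|\ge1/16$
such that, for $l\in G$ and all $\rho>0$,
$$
\omega(\{|\xi-l|<\rho\})\le F(l+\rho)-F(l-\rho)\le N\Lambda\rho .
$$
Take $l\in G$, $r\le1/16$, and a point $(t,y)\in D(l)$ with $\xi(t,y)=l$.
For $\theta=1$ the set in \eqref{hyp} lies in $\{|\xi-l|<4\rho\}$, so
\eqref{hyp} holds with $A=N\Lambda$. By Lemma \ref{chain},
$$
u<m_r:=r^{-N_3\Lambda}\quad\text{on at least half of }C_r(t+r^2,y).
$$
Lemma \ref{hit}, applied to $M(l+r)-u$ in
$\bar C_{2r^2,r}(t,y)\subset D(l+r)$, gives
$$
u(t,y)-m_r\le(1-c)(M(l+r)-m_r)_+,\qquad c=e^{-N\Lambda}.
$$
Since $u$ is caloric, $M(l)$ is the supremum of $u$ over such points
$(t,y)$. Therefore
\begin{equation}\label{step}
(M(l)-m_r)_+\le(1-c)(M(l+r)-m_r)_+,\qquad l\in G .
\end{equation}

Choose $1/2=l_0<l_1<\dots\le5/8$ with $|G\cap[l_k,l_{k+1}]|=2^{-k-5}$.
Put
$$
\varepsilon=\frac{c}{128(N_3\Lambda+1)},\qquad r=\varepsilon2^{-k}.
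$$
The set $G\cap[l_k,l_{k+1}-r]$ has measure at least $2^{-k-6}$. Hence it
contains at least $1/(128\varepsilon)$ points with mutual distances at
least $r$. Using \eqref{step} at each of them, together with the
monotonicity of $M$, we get
$$
M(l_k)\le(2^k/\varepsilon)^{N_3\Lambda}+2^{-N_3\Lambda-1}M(l_{k+1}).
$$
Since $u$ is bounded, iterating gives
$M(1/2)\le2\varepsilon^{-N_3\Lambda}\le e^{N\Lambda^2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $p>d+1$]
Now $\nu=p/q>1$, and $\omega$ is not superadditive in space. However,
$\mu(I):=\omega(I\times B_1)$ is a measure on the time axis, of total mass
at most $\Lambda$. We show that $u$ is at most $\exp(r^{-\alpha})$ on half
of most cylinders of radius $r$, with $\alpha<1$, whereas the probability
of escaping these low values is almost as small as $\exp(-1/r)$.

Put $\alpha=(\nu+1)/(\nu+2)$ and $\beta=(1+\alpha)/2$. Throughout the
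proof
\begin{equation}\label{rsmall}
\log(1/r)\ge N_4\Lambda^\nu,
\end{equation}
where $N_4=N_4(d,\delta,p)$ is as large as the steps below require.

\emph{Step 1: good time intervals.} Let $I_j=[2jr^2,2(j+1)r^2)$. Call $j$
\emph{good} if
$$
\mu(I_i\cup\dots\cup I_j)\le(j-i+1)r\quad\text{for all integers }i\le j .
$$
At most $\Lambda/r$ indices are bad. Indeed, take the largest bad $j$ and
a block $\{i,\dots,j\}$ violating the inequality, and repeat with the bad
indices less than $i$. The resulting blocks are disjoint and cover all bad
indices, and their total length is at most $\Lambda/r$.

Let $j$ be good, $t=2jr^2$, and $(t,y)\in D(3/4)$. Put
$\theta=r^{-\nu/(\nu+2)}$. For $\rho\ge r/2$,
$$
\frac{\mu([t-2\rho^2/\theta,\,t+2r^2])}\rho
\le4+\min\Big(\frac\rho{\theta r},\frac\Lambda\rho\Big)
\le4+\Big(\frac\Lambda{\theta r}\Big)^{1/2}=:A .
$$
So \eqref{hyp} holds, and $A^\nu\le N\Lambda^\nu\theta$ by the choice of
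$\theta$. By \eqref{rsmall} we have
$N\Lambda^\nu\theta\log(1/r)\le r^{-\alpha}$. Lemma \ref{chain} now shows
that
\begin{equation}\label{low}
u<m:=\exp(r^{-\alpha})\quad\text{on at least half of }C_r(t+r^2,y).
\end{equation}

\emph{Step 2: a growth estimate.} Put
$$
T=8\Lambda r,\qquad\rho=\rho(r)=N_5\Lambda(\log(1/r))^{-1/\nu},
$$
where $N_5\ge1$ is chosen below, before $N_4$. By \eqref{rsmall},
$T\le\rho^2\le\rho$. We claim that, if $l+\rho\le3/4$, then
\begin{equation}\label{growth}
M(l)\le\exp(r^{-\alpha})+\exp(-r^{-\beta})M(l+\rho).
\end{equation}

Choose a compact set $\Gamma\subset Q\cap\{u<m\}$ that omits from
$Q\cap\{u<m\}$ a set of measure at most $|C_r|/4$. Start the process at
$z\in D(l)$. Let $\gamma$ be the hitting time of $\Gamma$, and let $\tau$
be the exit time from $C_{T,\rho}(z)\subset D(l+\rho)$. Then
$$
u(z)=E_zu(z_{\gamma\wedge\tau})
\le m+\big[P_z(\tau<T)+P_z(\tau=T<\gamma)\big]M(l+\rho).
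$$

By Theorem \ref{key}(ii), $P_z(\tau<T)\le\exp(-c\rho^2/T)$ with
$$
c=\exp\big(-N[1+(\Lambda/\rho)^\nu]\big)=e^{-N}r^{N/N_5^\nu}.
$$
Fix $N_5$ so that $N/N_5^\nu\le(1-\beta)/2$. Since
$\rho^2/T\ge(8r)^{-1}(\log(1/r))^{-2}$, condition \eqref{rsmall} gives
$c\rho^2/T\ge r^{-\beta}+1$.

Next, the time interval of $C_{T,\rho}(z)$ contains at least
$T/(2r^2)-2-\Lambda/r\ge1/r$ good intervals $I_j$. Suppose that at the left
end $t$ of one of them the process is at $y$, with $(t,y)\in D(3/4)$. By
\eqref{low}, $\Gamma$ occupies at least a quarter of $C_r(t+r^2,y)$, and
$\omega(C_{2r^2,r}(t,y))\le\mu(I_j)\le r$. By Theorem \ref{key}(i) the
process hits $\Gamma$ during $I_j$ with probability at least
$c_2=c_2(d,\delta,p)>0$. The Markov property yields
$$
P_z(\tau=T<\gamma)\le(1-c_2)^{1/r}\le\exp(-r^{-\beta}-1).
$$
This proves \eqref{growth}.

\emph{Step 3: iteration.} Let $r_0$ give equality in \eqref{rsmall}, and put
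$$
r_{k+1}=r_k^{\beta/\alpha},\qquad L_k=r_k^{-\alpha},\qquad
l_k=1/2+\sum_{i<k}\rho(r_i).
$$
If $N_4$ is large, then
$$
\sum_k\rho(r_k)=N_5N_4^{-1/\nu}\sum_k(\alpha/\beta)^{k/\nu}\le1/4 .
$$
So \eqref{growth} applies and reads
$M(l_k)\le e^{L_k}+e^{-L_{k+1}}M(l_{k+1})$. Since $u$ is bounded and
$L_k\ge1$,
$$
M(1/2)\le e^{L_0}+1+e^{-L_1}+e^{-L_1-L_2}+\dots\le e^{L_0}+2 .
$$
It remains to note that $L_0=\exp(\alpha N_4\Lambda^\nu)$ and
$\Lambda^\nu\le N(1+K^p)$.
\end{proof}

\section{Applications}\label{s4}

Put $a=\sigma^2/2$ and $Lu=a^{ij}D_{ij}u+b^iD_iu$.

\begin{theorem}\label{pde}
Let $C=C_{2R^2,R}$, and let $K$ and $\cN$ be as in Theorem \ref{main}.
Suppose that $u\in W^{1,2}_{p,q,\mathrm{loc}}(C)\cap C(\bar C)$ is
nonnegative and $\partial_tu+Lu=-f$ a.e.\ in $C$. Then, for
$R^2\le t\le3R^2/2$ and $|x|,|y|\le R/2$,
$$
u(t,y)\le\cN u(0,x)+N(d,\delta,p,K)R^{d/p}\|f\|_{L_{p,q}(C)} .
$$
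\end{theorem}

\begin{proof}
We may assume that $f\in L_{p,q}(C)$. By continuity of $u$ we may pass to
slightly smaller cylinders and assume that $u\in W^{1,2}_{p,q}(C)$. We may
also take $R=1$. The equation shows that $b^iD_iu\in L_{p,q}(C)$. Let
$b_n=bI_CI_{|b|\le n}$. Then $u$ solves the equation with drift $b_n$ and
with $f$ replaced by $f_n=f+(b^i-b_n^i)D_iu$, and $f_n\to f$ in
$L_{p,q}(C)$.

Take a strong Markov process with coefficients $\sigma,b_n$. By It\^o's
formula,
$$
u(z)=E_zu(z_{\tau_C})+E_z\int_0^{\tau_C}f_n(z_s)\,ds .
$$
The first term is nonnegative and caloric, so Theorem \ref{main} applies
to it. By Theorem \ref{abp}, the second is bounded in absolute value by
$N(K)\|f_n\|_{L_{p,q}(C)}$. Now let $n\to\infty$.
\end{proof}

The constant in Harnack's inequality deteriorates on small cylinders, but
only near few points. Let $Q_r(z)$ be the ball of radius $r$ about $z$ in
the parabolic metric $\varrho(z,z')=\max(|x-x'|,|t-t'|^{1/2})$, and put
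$$
\Sigma=\Big\{z:\limsup_{r\downarrow0}r^{-1}\|b\|^q_{L_{p,q}(Q_r(z))}>1\Big\}.
$$

\begin{theorem}\label{partial}
There is $\alpha=\alpha(d,\delta,p)>0$ such that, if $u$ is caloric in a
neighborhood of a point $z\notin\Sigma$, then
$u(z')-u(z)=O(\varrho(z,z')^\alpha)$ as $z'\to z$. The projection of
$\Sigma$ on the time axis has zero $1/2$-dimensional Hausdorff measure. If
$p\le d+1$, then $\Sigma$ has zero one-dimensional Hausdorff measure in the
metric $\varrho$.
\end{theorem}

\begin{proof}
Let $z=(t,x)\notin\Sigma$, and let $r$ be so small that
$\omega(Q_{2r}(z))\le4r$. Denote by $M$ and $m$ the supremum and the
infimum of $u$ in $Q_{2r}(z)$, and put $z^*=(t+5r^2/4,x)$. For
$z'=(t',x')\in Q_{r/2}(z)$, apply Theorem \ref{main} in $C_{2r^2,r}(t',x)$,
where $K^q\le4$. We get
$$
M-u(z^*)\le\cN(M-u(z')),\qquad u(z^*)-m\le\cN(u(z')-m),
$$
with $\cN=\cN(d,\delta,p)$. Using the two inequalities at two different
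points $z'$ and adding, we find
$$
\osc_{Q_{r/2}(z)}u\le(1-1/\cN)\osc_{Q_{2r}(z)}u .
$$
The first assertion follows by iteration.

To estimate $\Sigma$ we may assume that $b$ has compact support. Let
$p\le d+1$ and $\varepsilon>0$. Vitali's lemma provides disjoint balls
$Q_{r_i}(z_i)$ with $r_i<\varepsilon$ and $r_i<\omega(Q_{r_i}(z_i))$ whose
fivefold enlargements cover $\Sigma$. Let $U$ be the union of these balls.
By \eqref{super}, $\sum r_i\le\omega(U)$. Hence
$|U|\le N\varepsilon^{d+1}\|b\|^q$, and so $\omega(U)\to0$ as
$\varepsilon\downarrow0$. This proves the last assertion, which in turn
implies the one about the projection. For $p>d+1$, repeat the argument on
the time axis with the intervals $(t_i-r_i^2,t_i+r_i^2)$ and the absolutely
continuous measure $I\mapsto\omega(I\times\bR^d)$.
\end{proof}

\section{Examples}\label{s5}

In this section \eqref{pq} is assumed only where stated. All drifts below
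are bounded.

\begin{theorem}\label{sharp}
Let $p,q\in[1,\infty)$ and $d/p+1/q>1$. Then there exist
$\delta\in(0,1)$, Borel $\bS_\delta$-valued $\sigma_k$, bounded $b_k$, and
nonnegative solutions $u_k\in W^{1,2}_{d+3}(Q)$ of the corresponding
equations $\partial_tu_k+L_ku_k=0$ in $Q=C_{2,1}$ such that
$$
\|b_k\|\to0,\qquad u_k(0,0)\to0,\qquad\inf_ku_k(1,0)>0 .
$$
If $p\ge q$, one can take $\sigma_k$ to be the unit matrix.
\end{theorem}

\begin{theorem}\label{double}
Let \eqref{pq} hold with $p>d+1$, and let $\sigma$ be the unit matrix. For
every large $K$ there exist a bounded $b$ with $\|b\|\le K$ and a
nonnegative caloric function $u$ in $\bar Q$ such that
$$
u(1,0)\ge1/2,\qquad u(0,0)\le\exp\big(-\exp(K^{p/(p+d)}/N)\big).
$$
\end{theorem}

We use two constructions. The first is a moving trap. Let $e_1$ be the
first basis vector. For large $v$ put $r=v^{-1}\log v$ and
$$
b^v(t,x)=\big(ve_1-v^2(x-vte_1)\big)I_{0\le t\le2/v}\,I_{|x-vte_1|<r}.
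$$
Since $|b^v|\le2v\log v$, for $p\ge q$ we have
\begin{equation}\label{trapnorm}
\|b^v\|\le Nv^{1-d/p-1/q}(\log v)^{1+d/p}.
\end{equation}
Let $dx_t=dw_t+b^v(t,x_t)\,dt$ with $x_0=0$. Until $x_t$ leaves the trap,
$U_s=v\,x_{s/v^2}-se_1$ is a standard Ornstein--Uhlenbeck process. The
probability that such a process reaches the level $|U_s|=\log v$ before
time $2v$ is at most $Nv\exp(-(\log v)^2/N)$. Consequently
\begin{equation}\label{trap}
P\big(|x_t-vte_1|<r\text{ for all }t\le2/v\big)\to1
\quad\text{as }v\to\infty .
\end{equation}
On this event the process leaves $B_1$ before time $2/v$.

For $p<q$ the norm of $b^v$ is too large. In that case we use the diffusion
matrix to bring the process back many times to a very small set, and we
place the drift on this set.

\begin{lemma}\label{sweep}
Let $d/p+1/q>1$. There exist $\delta\in(0,1)$, bounded Borel functions
$h^k\ge0$ vanishing for $t\ge1$ with $\|h^k\|\to0$, and It\^o processes
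$x^k_t$ starting from the origin with drifts bounded by $h^k(t,x^k_t)$,
such that $P(\max_{t\le1}|x^k_t|<1)\to0$.
\end{lemma}

\begin{proof}
Fix an integer $A\ge8$, divisible by $4$, with $A^{d/p+1/q-1}\ge100$. Put
$n=A/4$. All processes below are built from a given Wiener process, with
coefficients that are constant between finitely many stopping times. Where
nothing else is prescribed, $\sigma_t$ is $\delta$ times the unit matrix and
the drift is zero.

\emph{Step 1: returns.} Given $|x|\le1/2$, let $e=x/|x|$, or any unit vector
if $x=0$. Start from $x$ with zero drift. Until $x_t\cdot e$ hits
$\{0,3/4\}$, let $\sigma_t$ have the eigenvalue $1/\delta$ along $e$ and the
eigenvalue $\delta$ on $e^\perp$. The point $0$ is hit first with
probability $1-4|x|/3$, and the mean hitting time is at most $\delta^2$.
The rest of the motion on $[0,1]$ is bounded by
$3\delta\max_{t\le1}|w_t|$.

Call this procedure a \emph{return}. Call it successful if the process stays
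in $B_1$ on $[0,1]$ and in $B_{1/(2A)}$ on $[A^{-2},1]$. We fix $\delta$ so
small that the probability of success is at least $1-4|x|/3-1/(2A)$. This
is at least $1/4$ for $|x|\le1/2$, and at least $1-2/A$ for $|x|\le1/A$. We
also require that $P(\delta\max_{t\le1}|w_t|<1/4)\ge1/2$.

\emph{Step 2: induction on scales.} Let $t_i=(2i-1)A^{-2}$ and
$$
E_0=[0,1),\qquad E_{k+1}=\bigcup_{i=1}^n(t_i+A^{-2}E_k),\qquad
h_k=A^kI_{E_k\times B_{A^{-k}}}.
$$
Note that $|E_k|\le A^{-k}$. We claim that for every $|x|\le1/2$ there is
an It\^o process starting from $x$, with drift $\beta_te_1$, such that
\begin{equation}\label{gain}
0\le\beta_t\le h_k(t,x_t),\qquad
E\int_0^{\tau_{C_1}}\beta_t\,dt\ge g_k:=32^{-k}/8 .
\end{equation}
We refer to this process, up to time $\tau_{C_1}$, as a \emph{$k$-run} in
$C_1$. By dilation and translation we obtain $k$-runs in any cylinder of
radius $\rho$. For them the expectation in \eqref{gain} is at least
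$\rho g_k$.

For $k=0$ take $\beta_t=1$ up to time $\tau_{C_1}$. Then
$\tau_{C_1}\ge1/4$ with probability at least $1/2$, and \eqref{gain}
follows.

To pass from $k$ to $k+1$, perform a return until time $t_1$. If at time
$t_i$, $i\le n$, the process is in $B_{1/(2A)}$ and has not left $B_1$,
perform a $k$-run in $C_{1/A}(t_i,0)$, followed by a return until time
$t_{i+1}$. Otherwise switch the drift off for good. Each run ends in
$\bar B_{1/A}$ no later than $t_{i+1}-A^{-2}$. Hence the $i$th run takes
place with probability at least $\frac14(1-2/A)^{i-1}\ge1/8$. The drift is
bounded by $h_{k+1}$, and the expectation in \eqref{gain} is at least
$(n/8)g_k/A=g_{k+1}$. This proves the claim.

\emph{Step 3: a periodic array of runs.} Let $k\ge1$ and $\rho=50^{-k}$.
Let $Y$ be the part of the lattice $\rho d^{-1/2}\mathbb Z^d$ lying in
$B_2$. Define $h^k=\rho^{-1}A^kI_{E\times S}$, where
$$
E=\bigcup_{0\le j<\rho^{-2}}\rho^2(j+E_k),\qquad
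S=\bigcup_{y\in Y}B_{\rho A^{-k}}(y).
$$
Since $|E|\le A^{-k}$ and $|S|\le NA^{-kd}$,
$$
\|h^k\|\le N\,50^kA^{k(1-d/p-1/q)}\le N2^{-k}.
$$
Start from the origin. At each time $j\rho^2<1$ at which the process has
not yet left $B_1$, choose $y\in Y$ within distance $\rho/2$ of its
position and perform a $k$-run in $C_\rho(j\rho^2,y)$. Let $\pi$ be the
probability of staying in $B_1$ on $[0,1]$. The expected number of runs is
at least $\pi\rho^{-2}$, so
$$
E\int_0^1\beta_t\,dt\ge\pi g_k/\rho .
$$
On the other hand, the last run ends in $B_2$. Therefore
$\int_0^1\beta_t\,dt\le2+\max_{t\le1}|m_t|$, where $m$ is the martingale
part of the first coordinate. It follows that
$\pi\le(2+2/\delta)\rho/g_k$, which tends to zero as $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Take $h^k$ from Lemma \ref{sweep}. By Theorem \ref{dkl} we can solve
$$
\partial_tu_k+\cP(D^2u_k)-h^k|Du_k|=0\quad\text{in }Q,\qquad
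u_k=1-|x|^2\quad\text{on }\partial'Q .
$$
Then $u_k$ solves a linear equation with some Borel $\bS_\delta$-valued
$\sigma_k$ and with $|b_k|\le h^k$. In particular, $0\le u_k\le1$, and
$u_k$ is caloric for the corresponding Markov process. By It\^o's formula,
$u_k(t,x^k_t)$ is a submartingale up to the exit from $Q$. Hence
$$
u_k(0,0)\le P\big(\max_{t\le1}|x^k_t|<1\big)\to0 .
$$
Since $b_k=0$ for $t\ge1$, Lemma \ref{gauss}, used with the exponents
$(d+1,d+1)$, bounds $u_k(1,0)$ from below independently of $k$.

If $p\ge q$, solve instead
$\partial_tu+\frac12\Delta u+b^v\cdot Du=0$ with the same boundary data,
and use \eqref{trapnorm} and \eqref{trap}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{double}]
We first empty a tube and then send the moving trap through it. Write
$x'=(0,x^2,\dots,x^d)$. For large $v$ put $T=2/v$ and
$\rho=T^{d/(p+d-1)}$, and let
$$
b(t,x)=b^v(t-1,x)+\frac{2\rho}T\frac{x'}{|x'|}\,
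I_{1-T\le t<1}\,I_{0<|x'|<\rho}\,I_{|x|<1}.
$$
The norm of the second term is at most
$N\rho^{1+(d-1)/p}T^{-d/p}=N$. So, by \eqref{trapnorm},
$\|b\|\le N(\log v)^{(p+d)/p}$. Define $v$ by setting this bound equal to
$K$. For large $K$ we have $r=v^{-1}\log v<\rho/2$.

Let $u(z)$ be the probability that the process started at $z$ leaves $Q$
through the set $\{1\le t\le1+T,\ |x'|\le r\}$. This function is caloric,
and $u(1,0)\ge1/2$ by \eqref{trap}.

Now start from $(0,0)$. The process
$W_t=\int_0^t(x'_s/|x'_s|)\cdot dw_s$ is a one-dimensional Wiener process.
By the It\^o--Tanaka formula,
$$
|x'_t|-W_t-\int_0^t\frac{x'_s}{|x'_s|}\cdot b(s,x_s)\,ds
$$
is nondecreasing. Suppose that the oscillation of $W$ on $[1-T,1+T]$ is
less than $\rho/2$ and that the process stays in $B_1$ until time $1$. Then
$|x'_s|\ge\rho$ for some $s\in[1-T,1]$, since otherwise $|x'|$ would gain
more than $\rho$ on this interval. Moreover, $x'\cdot b\ge0$ wherever
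$|x'|\ge r$. Thus $|x'_t|>\rho/2>r$ for $s\le t\le1+T$, and the process
cannot exit through the above set. Therefore
$$
u(0,0)\le N\exp\big(-\rho^2/(NT)\big),\qquad
\rho^2/T=(v/2)^{(p-d-1)/(p+d-1)} .
$$
Since $p>d+1$ and $\log v=(K/N)^{p/(p+d)}$, the assertion follows.
\end{proof}

\begin{remark}
Theorems \ref{main} and \ref{sharp} determine the range of finite
exponents for which Harnack's inequality holds for every $\delta$. We do not
claim that the powers of $K$ in Theorem \ref{main} are optimal. We also do
not determine the range for a fixed $\delta$ when $p<q$, and we do not treat
the endpoints $(p,q)=(d,\infty)$ and $(\infty,1)$.
\end{remark}

\section{Appendix}\label{app}

The following known results are stated in the form in which they were used.
Condition \eqref{pq} is in force, and $Q=C_{2,1}$.

\begin{theorem}[{\cite[Theorems 4.3 and 4.5]{K1}}]\label{abp}
Let $x_t$ be an It\^o process, $\gamma\le2$ a stopping time, and $f\ge0$ a
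Borel function. Then
$$
E\int_0^\gamma f(t,x_t)\,dt\le
N(d,\delta)\Big(1+E\int_0^\gamma|b_t|\,dt\Big)\|f\| .
$$
If $|b_t|\le h(t,x_t)$ for $t<\gamma$ and $\|h\|\le K$, then the left-hand
side is at most $N(d,\delta,p,K)\|f\|$.
\end{theorem}

In \cite{K1} the first estimate has the sharper factor
$\big(E\gamma+(E\int_0^\gamma|b_t|\,dt)^2\big)^{d/(2p)}$. The argument there
builds on work of A.\,I.~Nazarov.

\begin{theorem}[{\cite[Theorem 6.1]{K1}, \cite[\S2.10]{K0},
\cite[Section 6]{K2}}]\label{ito}
(i) If $\sigma$ is Borel and $\bS_\delta$-valued and $b\in L_{p,q}$, then
there is a strong Markov process whose trajectories solve \eqref{sde} for
every starting point.

(ii) Let $x_t$ be an It\^o process with bounded drift, let $C$ be a cylinder
containing $(0,x_0)$, and let $u\in W^{1,2}_{p,q}(C)\cap C(\bar C)$. Then
It\^o's formula holds for $u(t,x_t)$ up to the exit from $C$, and its
stochastic integral is a martingale.
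\end{theorem}

\begin{theorem}[{\cite{KS}; \cite[Theorem 3.5]{K2} with zero drift}]\label{ks}
Let $\kappa\in(0,1)$, and let $x_t$ be an It\^o process with zero drift and
$|x_0|\le1-\kappa$. If $\Gamma\subset C_1(1,0)$ is Borel and
$|\Gamma|\ge\kappa|C_1|$, then
$E\int_0^{\tau_Q}I_\Gamma(t,x_t)\,dt\ge c_0(d,\delta,\kappa)>0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.1]{DKL}}]\label{dkl}
Let $G(\xi,t,x)$ be Borel and Lipschitz in $\xi\in\bR^d$ uniformly in
$(t,x)$, with $G(0,\cdot,\cdot)$ bounded. Let $g$ be smooth in $\bar Q$.
Then the problem
$$
\partial_tu+\cP(D^2u)+G(Du,t,x)=0\quad\text{in }Q,\qquad
u=g\quad\text{on }\partial'Q
$$
has a unique solution in $W^{1,2}_{d+3}(Q)$. Its norm is bounded in terms of
$d$, $\delta$, $g$, the Lipschitz constant of $G$, and
$\sup|G(0,\cdot,\cdot)|$.
\end{theorem}

The result of \cite{DKL} is stated for convex operators and is applied here
to $-u$. By the parabolic embedding theorem, the norm in
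$W^{1,2}_{d+3}(Q)$ controls the norms of $u$ and $Du$ in $C(\bar Q)$.

\end{document}
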